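\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}

\title[A graded and filtered Smith inequality]{A graded and filtered Smith inequality for the Floer cohomology of symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a graded exact symplectomorphism of a Liouville domain, or a Hamiltonian diffeomorphism of a closed symplectically aspherical manifold, of dimension $2n$, and let $p$ be prime. We show that in the spectral sequence from $\HF(\phi^p)$ to $\HF(\phi)$, each degree of $\HF(\phi)$, together with its action filtration, is assembled from $(2n+1)(p-1)+1$ specified consecutive degrees of $\HF(\phi^p)$. This gives a graded Smith inequality with a sharp range of degrees and, in the Hamiltonian case, the bound $\gamma(\phi^p)\geq\gamma(\phi)/4n$ for the spectral norm over $\F_p$. We deduce that on tori and symplectically hyperbolic manifolds of every dimension, the iterates of a nontrivial Hamiltonian diffeomorphism stay away from the identity in the Hofer and $C^0$ metrics.
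\end{abstract}

\maketitle

\section{Introduction}

The fixed point Floer cohomology $\HF(\phi)$ of a symplectomorphism \cite{Fl,DS} is computed by a complex generated by the fixed points of $\phi$. Since these are the fixed points of a $\Z/p$-action on the fixed points of $\phi^p$, Smith theory suggests a relation between $\HF(\phi^p)$ and $\HF(\phi)$. Hendricks \cite{Hen} used Seidel--Smith localization \cite{SS} to construct a spectral sequence from the first group to the second when $p=2$, the tangent bundle is stably trivial, and the polarization class of $\phi$ vanishes. Seidel \cite{Sei} removed the topological hypotheses by means of an equivariant pair-of-pants product. Shelukhin and Zhao \cite{SZ} extended his theorem to all primes and all action windows. Equivariant products have since been constructed for Hamiltonian diffeomorphisms of general closed symplectic manifolds \cite{BX,BSWX}, and Lagrangian localization has been extended in \cite{Lar,BLM}.

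The Smith inequalities of \cite{Hen,Sei,SZ} compare total dimensions, one action window at a time. They do not say in which degrees $\HF(\phi^p)$ is nonzero. They bound the total length of the barcode of $\phi^p$ from below \cite{Sh1}, but they allow a long bar of $\phi$ to be accounted for by arbitrarily many short bars of $\phi^p$. In this paper we locate the degrees, and in doing so bound the number of pieces into which a bar can break.

We work with a connected symplectic manifold $(M,\omega)$ of dimension $2n>0$, in one of two settings.
\begin{itemize}
\item[(E)] $(M,d\lambda)$ is a Liouville domain with trivialized canonical bundle. The map $\phi$ is a graded symplectomorphism which is exact, meaning that $\phi^*\lambda-\lambda$ has a primitive vanishing near $\partial M$, and $\phi^p$ has no fixed points on $\partial M$.
\item[(A)] $M$ is closed, $\omega$ and $c_1$ vanish on $\pi_2(M)$, and $\phi$ is Hamiltonian. Only contractible orbits are used.
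\end{itemize}
The topological hypotheses of \cite{Hen} supply the trivialization and the grading in (E), by taking determinants. Coefficients are in $\F_p$ unless another field is named. We write $\HF^d_t(\phi)$ for Floer cohomology in degree $d$ and action less than $t$. As $t$ varies, this is a persistence module. For each $t$, the \emph{Tate spectral sequence} of \cite{Sei,SZ} has
\[
E_1^{i,j}(t)=\HF^j_{pt}(\phi^p),\qquad i,j\in\Z .
\]

\begin{theorem}\label{thm:main}
Let $\phi$ be as in \textup{(E)} or \textup{(A)}, with $\phi^p$ nondegenerate, and let $a\leq b$ be integers. Let the persistence module $V$ and the integer $\ell$ be given by either
\begin{itemize}
\item[(i)] $V_t=\bigoplus_{d=a}^b\HF^d_t(\phi)$ and $\ell=pa-(2n+1)(p-1)$, or
\item[(ii)] $V_t=\bigoplus_{d=a}^b\operatorname{im}\bigl(\HF^d_t(\phi)\to\HF^d(\phi)\bigr)$ and $\ell=pa-2n(p-1)$.
\end{itemize}
Then $V$ has a filtration by persistence submodules
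\[
0=W_{\ell-1}\subset W_\ell\subset\dots\subset W_{pb}=V
\]
such that $W_j/W_{j-1}$ embeds in $E_\infty^{-j,j}$. In particular, $W_j/W_{j-1}$ is a subquotient of the persistence module $t\mapsto\HF^j_{pt}(\phi^p)$.
\end{theorem}

The numerical form of the theorem is the following.

\begin{corollary}\label{cor:rank}
With the same notation, let $N=pb-\ell+1$ and $t_0\leq\dots\leq t_N$. Then
\begin{equation}\label{eq:persistent}
\rk\bigl(V_{t_0}\to V_{t_N}\bigr)\leq\sum_{i=0}^{N-1}\rk\Bigl(\HF^{pb-i}_{pt_i}(\phi^p)\to\HF^{pb-i}_{pt_{i+1}}(\phi^p)\Bigr).
\end{equation}
Moreover, with no nondegeneracy assumption,
\begin{equation}\label{eq:graded}
\sum_{d=a}^b\dim\HF^d(\phi)\leq\sum_{j=pa-2n(p-1)}^{pb}\dim\HF^j(\phi^p)^{\Z/p}.
\end{equation}
\end{corollary}

When $[a,b]$ contains all degrees, \eqref{eq:graded} is the inequality $\dim\HF(\phi)\leq\dim\HF(\phi^p)^{\Z/p}$ of \cite{Sei,SZ}. Neither end of the range in \eqref{eq:graded} can be moved inward. Indeed, for a small rotation of the ball, $\HF(\phi)$ and $\HF(\phi^p)$ are one-dimensional and lie both in degree $0$ or both in degree $2n$, according to the direction of rotation.

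The ungraded inequality shows that certain mapping classes do not have order a power of $p$. The graded one can exclude every finite order. As usual, if $\phi$ is the identity near $\partial M$, then $\HF(\phi)$ is defined after composing with a short Reeb flow near the boundary.

\begin{corollary}\label{cor:mcg}
Let $M$ be as in \textup{(E)}, and let $\phi$ be a graded exact symplectomorphism equal to the graded identity near $\partial M$. Suppose $\HF^d(\phi;\F_p)\neq0$ for some prime $p$ and some $d\notin[0,2n]$. Then $\phi$ has infinite order modulo compactly supported Hamiltonian isotopy.
\end{corollary}

\begin{proof}
By \eqref{eq:graded} with $a=b=d$, the group $\HF(\phi^p)$ is nonzero in a degree at least $p$ times as far from $[0,2n]$ as $d$ is. By induction, the groups $\HF(\phi^{p^k})$ occupy an unbounded set of degrees. If $\phi$ had finite order, only finitely many graded groups would occur.
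\end{proof}

In setting (A), let $\beta$ be the boundary depth, that is, the length of the longest finite bar, and let $\gamma$ be the spectral norm.

\begin{corollary}\label{cor:prime}
In setting \textup{(A)}, for every $\phi$ and every prime $p$, we have over $\F_p$
\[
\beta(\phi^p)\geq\frac{p\,\beta(\phi)}{(2n+1)(p-1)+1}\geq\frac{\beta(\phi)}{2n+1},
\qquad
\gamma(\phi^p)\geq\frac{p\,\gamma(\phi)}{4n(p-1)+1}\geq\frac{\gamma(\phi)}{4n}.
\]
\end{corollary}

These bounds do not deteriorate as $p$ grows. They therefore bear on a question going back to Polterovich: can the iterates of a nontrivial Hamiltonian diffeomorphism of an aspherical manifold accumulate at the identity? See \cite{AS} and \cite[Question 3.1]{GG}. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} showed that this does not happen generically. Alizadeh and Shelukhin \cite{AS} recently showed that it does not happen on surfaces of positive genus, nor for autonomous maps of symplectically hyperbolic manifolds.

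Call a class in $H^2(M;\R)$ \emph{$\tilde d$-bounded} if a form representing it has a bounded primitive on the universal cover. Put $\gamma^*(\phi)=\sup_p\gamma(\phi;\F_p)$. This is at most the Hofer norm of $\phi$.

\begin{theorem}\label{thm:recurrence}
In setting \textup{(A)}, suppose that $c_1(M)$ is $\tilde d$-bounded, or that $[\omega]$ is $\tilde d$-bounded, or that $\phi$ is autonomous. Then
\[
\liminf_{k\to\infty}\gamma^*(\phi^k)\geq\frac{\gamma(\phi;\Q)}{4n}.
\]
If $\phi\neq\id$, the iterates $\phi^k$, $k\geq1$, are bounded away from the identity in both the Hofer metric and the $C^0$ metric.
\end{theorem}

The first case covers all Hamiltonian diffeomorphisms of aspherical manifolds with $c_1=0$, such as $T^{2n}$, and of products of surfaces of positive genus. The second covers all those of symplectically hyperbolic manifolds. By placing the support in a large torus, we also obtain the $C^0$ statement for compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$.

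Theorem \ref{thm:main} has two geometric ingredients. They concern the Tate complex $\cT(\phi)$ of the $\Z/p$-action on the Floer theory of $\phi^p$, and the algebraic Tate complex $\cS(\CF(\phi))$ of $\CF(\phi)^{\otimes p}$. Each is a sum over $i\in\Z$ of copies of the underlying complex, labelled by symbols $e_i$ of degree $i$. We write $F^i$ for the sum of the copies with label at least $i$. The first ingredient is a form of Poincar\'e duality.

\begin{proposition}\label{prop:duality}
Given regular data defining $\cT(\phi)$, there are regular data for $\phi^{-1}$ for which $\cT(\phi^{-1})$ is the dual complex. The generator dual to $xe_i$ is $\pm\bar xe_{1-i}$, where the reversed orbit $\bar x$ has degree $2n-|x|$ and action opposite to that of $x$.
\end{proposition}

The second is the product isomorphism, which we quote.

\begin{theorem}[{Seidel \cite{Sei}, Shelukhin--Zhao \cite[Theorem A]{SZ}}]\label{thm:SZ}
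Let $\phi$ be as in \textup{(E)} or \textup{(A)}, with $\phi^p$ nondegenerate. The equivariant pair-of-pants product
\[
P_\phi\colon\cS(\CF(\phi))\to\cT(\phi)
\]
is a chain map of degree zero which preserves each $F^i$ and does not increase action. It induces an isomorphism on cohomology in every action window.
\end{theorem}

The map $P_\phi$ gives the upper bound on degrees in Theorem \ref{thm:main}, and the transpose of $P_{\phi^{-1}}$ gives the lower bound. The idea of playing a coproduct against the product is due to Seidel \cite[Remark 6.10]{Sei}, and is carried out for local Floer cohomology in \cite{SZ}. Related uses of these operations are the local divisibility bound of \cite{BSWX} and Shelukhin's study of $p$-adic actions through barcodes \cite{Sh2}.

The paper is arranged as follows. Section 2 fixes conventions, describes the two Tate complexes, and proves Proposition \ref{prop:duality}. Section 3 proves Theorem \ref{thm:main} and Corollaries \ref{cor:rank} and \ref{cor:prime}. Section 4 passes from prime iterates to all iterates and proves Theorem \ref{thm:recurrence}. We end with a remark on what remains open.

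\section{Tate complexes and $\HF(\phi^p)$}

In this section we recall the structures we need. Apart from Proposition \ref{prop:duality}, the material is known.

\subsection{Floer cohomology with the action filtration}

We grade Floer cohomology so that the pair-of-pants product has degree zero. In setting (A) this gives $\HF^*(\phi)\cong H^*(M)$. We choose the sign of the action $\cA$ so that the differential decreases it. The action of a cochain is the largest action of a generator appearing in it, and $\HF_t$ is the cohomology of the subcomplex $\CF_{<t}$.

For nondegenerate $\phi$, the complex $\CF(\phi)$ is isomorphic, as a graded filtered complex, to a finite sum of complexes of two kinds \cite{Bar}: a single generator $x$, or two generators with $dy=x$. These contribute interval modules, or \emph{bars}, $(\cA(x),\infty)$ and $(\cA(x),\cA(y)]$ in degree $|x|$. We write $\beta_j(\phi)$ for the greatest length of a finite bar in degree $j$, or zero if there is none. Thus $\beta=\max_j\beta_j$.

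For the rest of this subsection we are in setting (A), over any field. If $H_\theta$, $\theta\in\R/\Z$, generates $\phi$, then $kH_{k\theta}$ generates $\phi^k$. We take $H$ to have mean zero. Let $c_+(\phi)$ and $c_-(\phi)$ be the left endpoints of the infinite bars in degrees $0$ and $2n$, so that $\gamma=c_+-c_-$. We use the following standard facts \cite{Sch}. The numbers $c_\pm$ are $1$-Lipschitz in the uniform norm of $H$, extend to degenerate maps, lie in the action spectrum, and satisfy $c_-(\phi^{-1})=-c_+(\phi)$. In particular,
\begin{equation}\label{eq:sum}
c_-(\phi)+c_-(\phi^{-1})=-\gamma(\phi).
\end{equation}
The function $\gamma$ is a nondegenerate conjugation-invariant norm, bounded by the Hofer norm. By the K\"unneth formula, $\gamma(\phi\times\psi)=\gamma(\phi)+\gamma(\psi)$. The function $\beta$ is also Lipschitz in $H$.

We will also use that
\begin{equation}\label{eq:largep}
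\lim_{p\to\infty}\gamma(\phi;\F_p)=\gamma(\phi;\Q).
\end{equation}
For nondegenerate $\phi$ this holds because the barcode is determined by the ranks of finitely many integer matrices. The general case follows because the Lipschitz bound is independent of the field.

\begin{lemma}[Kislev--Shelukhin \cite{KS}]\label{lem:KS}
For $\psi,\chi\in\Ham(M)$ and $\eta>0$, the structure map $\HF^j_t(\psi\chi)\to\HF^j_{t+\gamma(\psi)+2\eta}(\psi\chi)$ factors through $\HF^j_{t-c_-(\psi)+\eta}(\chi)$. Moreover $\beta(\psi)\leq\gamma(\psi)$.
\end{lemma}

The two maps in the factorization are the products with representatives of the unit for $\psi^{-1}$ and for $\psi$ of nearly minimal action.

The next lemma is the $C^0$ continuity theorem of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}. We repeat their argument, because we need the estimate to be uniform in the field.

\begin{lemma}\label{lem:C0}
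If $\psi\in\Ham(M)$ tends to the identity in $C^0$, then $\gamma^*(\psi)\to0$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. In a product Darboux chart on $M\times M$, the exchange of factors is unitary, so it is generated by a quadratic Hamiltonian. Cutting this off, we find a small ball $B\subset M$ and $S\in\Ham(M\times M)$ of Hofer norm at most $\epsilon$ which exchanges the factors of $B\times B$. Let $U=B'\times B'$ for a ball $B'\Subset B$. Choose a $C^2$-small Morse function $f$ on $M\times M$ with oscillation at most $\epsilon$ and all critical points in $U$. Its time-one map $g$ fixes only the critical points.

The commutator $\Theta=(\psi\times\id)S^{-1}(\psi\times\id)^{-1}S$ has Hofer norm at most $2\epsilon$. For $\psi$ close to the identity it agrees with $\psi\times\psi^{-1}$ on $U$. Hence $\Xi=\Theta^{-1}(\psi\times\psi^{-1})$ is the identity on $U$, and it tends to the identity in $C^0$ with $\psi$. Eventually $\Xi g$ has the same fixed points as $g$. The action of $\Xi$ is constant on the connected set $U$, so the spectrum of $\Xi g$ has diameter at most $\epsilon$. Over every field, therefore,
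\[
2\gamma(\psi)=\gamma(\psi\times\psi^{-1})\leq\gamma(\Theta)+\gamma(\Xi g)+\gamma(g^{-1})\leq4\epsilon.\qedhere
\]
\end{proof}

\subsection{The algebraic and the geometric Tate complex}

Let $C$ be a finite-dimensional graded filtered complex. A generator $\sigma$ of $\Z/p$ acts on $C^{\otimes p}$ by cyclic permutation with Koszul signs. Put
\[
\cS(C)=\bigoplus_{i\in\Z}C^{\otimes p}e_i,\qquad
d(xe_i)=(-1)^i(dx)e_i+(\delta_ix)e_{i+1},
\]
where $\delta_i=1-\sigma$ for even $i$ and $\delta_i=1+\sigma+\dots+\sigma^{p-1}$ for odd $i$. The action of a word is the sum of the actions of its letters. The same formula defines the Tate complex of any bounded complex of $\F_p[\Z/p]$-modules. The result is acyclic if the given complex is acyclic or consists of free modules.

The equivariant Floer complex of \cite{Sei,SZ} is a family Floer complex, in the sense of \cite{Hut}, over $S^\infty/(\Z/p)$. For odd $p$ one takes $S^\infty\subset\mathbb C^\infty$ with the invariant Morse function
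\[
f(z)=\sum_k\bigl(k|z_k|^2+\epsilon\operatorname{Re}z_k^p\bigr).
\]
For $p=2$ one takes the real sphere and $\sum_k kz_k^2$. There is one free orbit of critical points in each index $i\geq0$. One chooses a metric, and almost complex structures $J_{\theta,z}$ for $\phi^p$, invariant under the shift of coordinates in $S^\infty$. The choices are equivariant for $\Z/p$, which acts on $S^\infty$ by scalars and rotates loops through $1/p$ of a turn. Near a preferred critical point in each orbit, $J_{\theta,z}$ is the structure defining $\CF(\phi^p)$. The differential counts pairs $(w,u)$, modulo $\Z/p$ and translation, where $w$ is a gradient trajectory and $u$ solves Floer's equation for $J_{\theta,w(s)}$.

Inverting the shift amounts to letting $k$ range over $\Z$. The result is
\[
\cT(\phi)=\bigoplus_{i\in\Z}\CF(\phi^p)e_i .
\]
Its differential does not increase action, preserves $F^i$, and induces the Floer differential, up to sign, on $F^i/F^{i+1}$. The complex is finite-dimensional in each total degree, so no completion is needed. The Tate spectral sequence is that of the filtration $F^i$ on $\cT(\phi)_{<pt}$. Its second page is the Tate cohomology of $\Z/p$ with coefficients in $\HF_{pt}(\phi^p)$.

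Two comments relate Theorem \ref{thm:SZ} to its formulation in \cite{SZ}. First, $P_\phi$ preserves $F^i$ for the same reason that the differential does: its component from $e_i$ to $e_{i'}$ is defined using gradient trajectories from index $i'$ down to index $i$. Second, the windows in \cite{SZ} are generic. We have only finitely many actions, so every window gives the same complexes as a generic one. The perturbation defining $P_\phi$ is chosen small compared with the nonzero differences between these actions, and then one chain map serves for all windows.

\subsection{Reversal of trajectories and the proof of Proposition \ref{prop:duality}}

The proof is the usual one for Poincar\'e duality in Floer theory, together with the observation that $-f$ is isomorphic to $f$.

\begin{proof}[Proof of Proposition \ref{prop:duality}]
For odd $p$, define an involution of the two-sided sphere by $\rho(z)_k=\zeta\bar z_{-k}$, where $\zeta^p=-1$. Then $f\circ\rho=-f$, and $\rho$ conjugates the shift and the generator of $\Z/p$ to their inverses. The critical points of indices $2k$ and $2k+1$ lie on the $k$th coordinate circle, at $z_k^p=-1$ and $z_k^p=1$ respectively. So $\rho$ sends index $i$ to index $1-i$. Taking $\zeta$ to be the product of the two preferred points on a coordinate circle, we arrange that $\rho$ respects preferred points. For $p=2$ we use $\rho(z)_k=z_{1-k}$, for which $f\circ\rho=1-f$.

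For $\phi^{-1}$, take the pullback of the metric by $\rho$, and $J'_{\theta,z}=J_{-\theta,\rho(z)}$. Time reversal also inverts the rotation of loops, so these data are equivariant. They are shift invariant, and in setting (E) they have the same convexity at the boundary as the original data. The assignment
\[
\bigl(w(s),u(s,\theta)\bigr)\longmapsto\bigl(\rho(w(-s)),u(-s,-\theta)\bigr)
\]
identifies the moduli spaces for $\phi$ with those for $\phi^{-1}$, exchanging input and output. It also identifies the linearized operators, so the new data are regular. Reversing an orbit negates its action and replaces its degree $j$ by $2n-j$.

It remains to compare orientations when $p$ is odd. The orientation line of $x$ is the determinant line of a Cauchy--Riemann operator on a cap. Gluing the caps for $x$ and $\bar x$ gives an operator on a closed surface, which has a complex orientation. This makes the two lines dual, compatibly with $\Z/p$. The signs of a cylinder and of its reverse are both found by capping the two ends and comparing with that complex orientation. Likewise, the stable and unstable orientation lines of a critical point are dual through the orientation of a finite-dimensional sphere containing the trajectories in question, and $\Z/p$ preserves this orientation. Hence the two differentials are adjoint, with the usual Koszul signs.
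\end{proof}

\section{Existence of a retraction}

In this section we show that $V$ is a retract of the part of Tate cohomology lying in Floer degrees $\ell$ through $pb$. Throughout, $\phi^p$ is nondegenerate and
\[
\nu=2n(p-1).
\]
For an integer $D$, consider the persistence modules
\[
T^D_t=H^D\bigl(\cT(\phi)_{<pt}\bigr),\qquad S^D_t=H^D\bigl(\cS(C)_{<pt}\bigr).
\]
In either one, let $G_j$ be the submodule of classes represented in $F^{D-j}$, that is, by cocycles whose coefficients all have degree at most $j$. The \emph{leading term} of such a cocycle is its coefficient of degree $j$, which is itself a cocycle. By construction,
\begin{equation}\label{eq:Einfty}
G_jT^D/G_{j-1}T^D=E_\infty^{D-j,j}.
\end{equation}

We first add degree information to the familiar quasi-Frobenius isomorphism (compare \cite[Section 3]{SZ} and \cite{Sh1}).

\begin{lemma}\label{lem:frobenius}
Let $C$ have bars $I_\alpha$ in degrees $d_\alpha$. For each $D$ there is an isomorphism $S^D\cong\bigoplus_\alpha I_\alpha$ under which $I_\alpha\subset G_{pd_\alpha}$. The projection to $I_\alpha$ vanishes on $G_{pd_\alpha-p}$. If $I_\alpha$ is infinite, it vanishes on $G_{pd_\alpha-1}$.
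\end{lemma}

\begin{proof}
Write $C=\bigoplus C_\alpha$ as in Section 2.1. Then $C^{\otimes p}$ is the direct sum of the $C_\alpha^{\otimes p}$ and a complex whose basis words are permuted freely, up to sign. The latter has no Tate cohomology at any action level. So we may assume $C=C_\alpha$.

If $C$ has one generator $x$, then $\sigma$ fixes $x^{\otimes p}$. For $t>\cA(x)$ the group $S^D_t$ is spanned by $x^{\otimes p}e_{D-pd_\alpha}$, and the claims follow.

Suppose $C$ has generators with $dy=x$. The complex $(C^{\otimes p})_{<pt}$ is zero for $t\leq\cA(x)$ and acyclic for $t>\cA(y)$. For the remaining $t$, it contains $x^{\otimes p}$ but not $y^{\otimes p}$. Its quotient by the subcomplex spanned by $x^{\otimes p}$ then consists of free modules. So $S^D_t$ is one-dimensional, again spanned by $x^{\otimes p}e_{D-pd_\alpha}$. Every word other than $y^{\otimes p}$ has degree greater than $pd_\alpha-p$, so $G_{pd_\alpha-p}=0$.
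\end{proof}

The next lemma saves us from computing the composite of the product and the coproduct. For a finite sum of bars $X=\bigoplus_{\alpha\in B}I_\alpha$ and a subset $B'\subset B$, write $X_{B'}$ for the corresponding summand.

\begin{lemma}\label{lem:corner}
Let $h$ be an automorphism of $X$, let $B_1,B_2\subset B$, and put $B_0=B_1\cap B_2$. Suppose that each bar having the same interval as a member of $B_0$ belongs to $B_1\cup B_2$. Then the identity of $X_{B_0}$ factors through the component $h_{21}\colon X_{B_1}\to X_{B_2}$ of $h$.
\end{lemma}

\begin{proof}
A nonzero morphism from the bar $(s,t]$ to the bar $(s',t']$ requires $s'\leq s$ and $t'\leq t$, and the endomorphisms of a bar are scalars. Morphisms between sums of bars are therefore block triangular, with one diagonal block of scalars for each interval $I$. Diagonal blocks multiply under composition, and an endomorphism is invertible exactly when its diagonal blocks are.

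Let $I$ occur in $B_0$, with multiplicities $m,m_0,m_1,m_2$ in $B,B_0,B_1,B_2$. The $I$-block of $h_{21}$ is an $m_2\times m_1$ submatrix of an invertible $m\times m$ matrix. Its rank is thus at least $m_1+m_2-m=m_0$. Choosing matrices for each $I$, we obtain $\iota_0\colon X_{B_0}\to X_{B_1}$ and $\pi_0\colon X_{B_2}\to X_{B_0}$ such that all diagonal blocks of $\pi_0h_{21}\iota_0$ are identities. This composite is invertible, and we compose $\pi_0$ with its inverse.
\end{proof}

\begin{proposition}\label{prop:retract}
Let $V$ and $\ell$ be as in Theorem \ref{thm:main}. For each $D$ there are morphisms of persistence modules $\iota\colon V\to T^D$ and $\pi\colon T^D\to V$ with
\[
\pi\iota=\id,\qquad\iota(V)\subset G_{pb},\qquad\pi(G_{\ell-1})=0.
\]
\end{proposition}

\begin{proof}
Let $C=\CF(\phi)$, and use the data of Proposition \ref{prop:duality} for $\phi^{-1}$. Then $\CF(\phi^{-1})$ is dual to $C$. Pairing $e_i$ with $e_{1-i}$ identifies the dual of $\cS(\CF(\phi^{-1}))$ with $\cS(C)$, formed using the generator $\sigma^{-1}$. Lemma \ref{lem:frobenius} applies with either generator. The transpose of $P_{\phi^{-1}}$ is thus a chain map
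\[
Q\colon\cT(\phi)\to\cS(C).
\]
Dual generators have total degrees adding to $2n+1$ in the geometric complexes, and to $2np+1$ in the algebraic ones. So $Q$ has degree $\nu$. Duality reverses both filtrations, so $Q$ preserves $F^i$ and does not increase action. Its restriction to action less than $pt$ is the transpose of $P_{\phi^{-1}}$ in the window $(-pt,\infty)$, and is a quasi-isomorphism by Theorem \ref{thm:SZ}.

We now have isomorphisms of persistence modules
\[
S^D\xrightarrow{\ P_\phi\ }T^D\xrightarrow{\ Q\ }S^{D+\nu},\qquad
P_\phi(G_j)\subset G_j,\quad Q(G_j)\subset G_{j+\nu}.
\]
By Lemma \ref{lem:frobenius}, $h=QP_\phi$ is an automorphism of the sum $X$ of the bars of $\phi$. Let $B_1$ consist of the bars of degree at most $b$. In case (i) let $B_2$ consist of the bars of degree at least $a$, and in case (ii) of the infinite bars of degree at least $a$. In both cases $X_{B_0}\cong V$ and Lemma \ref{lem:corner} applies. Put
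\[
\iota=P_\phi\,\iota_0,\qquad\pi=\pi_0\circ\mathrm{pr}_{B_2}\circ Q .
\]
Then $\pi\iota=\id$, and $\iota(V)\subset G_{pb}$ because $X_{B_1}\subset G_{pb}$. Finally, $\ell-1+\nu$ equals $pa-p$ in case (i) and $pa-1$ in case (ii). By Lemma \ref{lem:frobenius}, $\mathrm{pr}_{B_2}$ vanishes on $G_{\ell-1+\nu}$, so $\pi$ vanishes on $G_{\ell-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $D=0$ and $W_j=\iota^{-1}(G_j)$. By Proposition \ref{prop:retract}, $W_{pb}=V$ and $W_{\ell-1}=0$. The map $\iota$ embeds $W_j/W_{j-1}$ in $G_j/G_{j-1}$, which is $E_\infty^{-j,j}$ by \eqref{eq:Einfty}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Let $W'\subset W$ be persistence modules and $s\leq t\leq t'$. The kernel of $W_s\to(W/W')_t$ maps into $W'_t$. Hence
\[
\rk(W_s\to W_{t'})\leq\rk\bigl((W/W')_s\to(W/W')_t\bigr)+\rk(W'_t\to W'_{t'}).
\]
Apply this successively to $W_{pb}\supset W_{pb-1}\supset\cdots$. Passing to a subquotient does not increase the rank of a structure map, so \eqref{eq:persistent} follows.

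For \eqref{eq:graded}, perturb $\phi$ so that $\phi^p$ is nondegenerate, and use case (ii) of Theorem \ref{thm:main} for large $t$. The group $E_\infty^{-j,j}$ is a subquotient of $\widehat H^{-j}(\Z/p;\HF^j(\phi^p))$, whose dimension is at most that of the invariants.
\end{proof}

From now on we are in setting (A). Write $T^D_\infty$ for $T^D_t$ with $t$ large. By Theorem \ref{thm:SZ} and Lemma \ref{lem:frobenius},
\[
\dim T^D_\infty=\dim H^*(M)=\dim\HF(\phi^p).
\]
So the spectral sequence degenerates at $E_1$ for large $t$. In other words, a cocycle in $F^{D-j}$ represents an element of $G_{j-1}T^D_\infty$ exactly when its leading term vanishes in $\HF^j(\phi^p)$. In particular $G_{2n}T^D_\infty=T^D_\infty$.

\begin{lemma}\label{lem:lower}
Suppose $w\in G_jT^D_t$ has image in $G_{j-1}T^D_\infty$. Then its image at level $t+\beta_j(\phi^p)/p$ already lies in $G_{j-1}$.
\end{lemma}

\begin{proof}
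The leading term $x$ of a representative is exact in $\CF(\phi^p)$. So $x=dx'$ with $\cA(x')<pt+\beta_j(\phi^p)$. Subtract $\pm d(x'e_{D-j})$ from the representative.
\end{proof}

Take $D=2n+1$. For $m\geq0$, define
\[
\kappa_m(\phi)=\inf\bigl\{pt:\ \text{the image of }G_{2n+m}T^D_t\text{ in }T^D_\infty\text{ is not contained in }G_{2n-1}\bigr\}.
\]
These numbers are nonincreasing in $m$, and they satisfy
\begin{equation}\label{eq:kappa}
c_-(\phi^p)\leq\kappa_0,\qquad
\kappa_{m-1}\leq\kappa_m+\beta_{2n+m}(\phi^p)\quad(m\geq1),\qquad
\kappa_\nu\leq p\,c_-(\phi).
\end{equation}
The first inequality holds because the leading term of a class competing for $\kappa_0$ is nonzero in $\HF^{2n}(\phi^p)$. The second is Lemma \ref{lem:lower}. For the third, apply case (ii) of Proposition \ref{prop:retract} with $a=b=2n$, so that $\ell=2n$ and $pb=2n+\nu$. For $t>c_-(\phi)$ and $0\neq v\in V_t$, the class $\iota(v)$ lies in $G_{2n+\nu}$. Its image in $T^D_\infty$ is not killed by $\pi$, and so does not lie in $G_{2n-1}$.

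\begin{proof}[Proof of Corollary \ref{cor:prime}]
By continuity we may assume $\phi^p$ nondegenerate. Let $(s_0,s_1]$ be a finite bar of $\phi$ in degree $d$, and let $v$ generate it at a level $t$ just above $s_0$. Apply case (i) of Proposition \ref{prop:retract} with $a=b=d$. The class $\iota(v)\in G_{pd}$ vanishes in $T^D_\infty$. Apply Lemma \ref{lem:lower} to it $N=(2n+1)(p-1)+1$ times. Its image at level $t+N\beta(\phi^p)/p$ then lies in $G_{\ell-1}$, so the image of $v=\pi\iota(v)$ vanishes there. Letting $t\to s_0$ gives $p(s_1-s_0)\leq N\beta(\phi^p)$.

By \eqref{eq:kappa} and Lemma \ref{lem:KS}, $c_-(\phi^p)\leq p\,c_-(\phi)+\nu\gamma(\phi^p)$. Adding the same inequality for $\phi^{-1}$ and using \eqref{eq:sum} gives $p\gamma(\phi)\leq(2\nu+1)\gamma(\phi^p)$.
\end{proof}

\section{Existence of equivariant units of low action}

To treat an arbitrary iterate $\phi^k$, we compare it with $\phi^p$ for a prime $p=k+r$ with $r=o(k)$. Small gaps between primes are used in a similar spirit in \cite{Gur}. When $c_1$ is $\tilde d$-bounded, Lemma \ref{lem:KS} will bound all but $O(r)$ of the $\nu$ steps in \eqref{eq:kappa} by $\gamma(\phi^k)$. The following proposition handles the remaining steps.

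\begin{proposition}\label{prop:unit}
Given an integer $L\geq1$ and $R>0$, there is a constant $C=C(M,L,R)$ with the following property. Let $p$ be an odd prime, let $m\geq0$, and let $\phi$ be generated by $H$ with $\|H\|_{C^2}\leq R$ and $\phi^p$ nondegenerate. Then for any regular data there is $y\in F^0\cT(\phi)$ of total degree zero such that $dy\in F^{m+1}$, the $e_0$-coefficient of $y$ represents the unit, and
\[
\cA(y)\leq\frac pL\,c_+(\phi^L)+C(m+1).
\]
\end{proposition}

We will build $y$ by covering most of a circle of length $p$ with blocks of length $L$, and inserting a representative of the unit for $\phi^L$ in each block. The arrangement of blocks has to vary equivariantly over the sphere $S^m\subset S^\infty$. We may assume $m$ is odd, so that $S^m$ is the union of the unstable manifolds of the critical points of indices $0,\dots,m$.

Regard $\xi\in[0,1]^{\Z/p}$ as a periodic sequence. Call $j\in\Z/p$ \emph{good} for $\xi$ if, on the integers within distance $2L$ of a lift of $j$, the sequence $\xi$ is the indicator function of a residue class modulo $L$. Otherwise call $j$ \emph{bad}. The next lemma is an elementary relative of the Rokhlin-type lemmas of topological dynamics \cite{Lin}.

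\begin{lemma}\label{lem:tiling}
There is a smooth equivariant map $\xi\colon S^m\to[0,1]^{\Z/p}$ such that each $\xi(z)$ has at most $2(4L+1)(m+1)$ bad residues. It can be chosen so that, for each $I\subset\Z/p$, the point $(\frac12,\dots,\frac12)$ is a regular value of $(\xi_j)_{j\in I}$ on every unstable manifold.
\end{lemma}

\begin{proof}
The join of $m+1$ copies of $\Z/p$ is $(m-1)$-connected, so it receives an equivariant map from $S^m$. We first define $\xi$ continuously on the join. At a point $\sum_\alpha\tau_\alpha g_\alpha$ put $l_\alpha=p\tau_\alpha/\max_{\alpha'}\tau_{\alpha'}$. For $0\leq i<p$ put
\[
w^\alpha_{g_\alpha+i}=\min\{1,\max\{0,l_\alpha-i\}\},\qquad
v^\alpha_{g_\alpha+i}=\begin{cases}1&\text{if }L\mid i,\\0&\text{otherwise,}\end{cases}
\]
and define
\[
\xi_j=\sum_\alpha v^\alpha_j\,w^\alpha_j\prod_{\alpha'<\alpha}\bigl(1-w_j^{\alpha'}\bigr).
\]
This is equivariant. It is well defined and continuous because $w^\alpha$ tends to zero with $\tau_\alpha$. At least one $w^\alpha$ is identically $1$, so $\xi_j$ is a convex combination of the $v^\alpha_j$.

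Consider an interval of integers avoiding the at most $2(m+1)$ residues $g_\alpha$ and $g_\alpha+\lfloor l_\alpha\rfloor$. On it, each $w^\alpha$ is constantly $0$ or constantly $1$. So $\xi$ agrees there with a single $v^\alpha$, which is the indicator function of a class modulo $L$. This gives the bound on bad residues.

Pull back to $S^m$, approximate $\xi_0$ within $1/8$ by a generic smooth function, and define the other coordinates by equivariance. Since the action is free, multijet transversality gives the condition on regular values. Finally, compose each coordinate with a smooth nondecreasing function which is $0$ below $1/4$, is $1$ above $3/4$, and is the identity near $1/2$. This restores all the values $0$ and $1$, so good residues remain good.
\end{proof}

Recall that a Hamiltonian connection on a surface is a one-form $A$ with values in $C^\infty(M)$. If $R_A$ is its curvature, then a solution of the associated Floer equation with inputs $x_j$ and output $x$ satisfies
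\begin{equation}\label{eq:energy}
\cA(x)\leq\sum_j\cA(x_j)+\int\max_M|R_A| .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:unit}]
All implied constants below depend only on $M$, $L$ and $R$. Put $K_\theta=LH_{L\theta}$.

\emph{Step 1: the connections.} Let $\widetilde\Sigma$ be the $(s,\theta)$-plane with the points $(0,j)$, $j\in\Z$, removed. Let $\Sigma$ be its quotient by $\theta\mapsto\theta+p$, with the end $s=+\infty$ filled in. This is a sphere with $p$ inputs, one output at $s=-\infty$, and a $\Z/p$-action.

On $\widetilde\Sigma$, let $A^0=\chi(s)H_\theta\,d\theta$, where $\chi=1$ for $s\leq-1$ and $\chi=0$ for $s\geq-\frac12$. Next choose a map $\vartheta\colon\widetilde\Sigma\to\R/\Z$, invariant under $\theta\mapsto\theta+L$, such that:
\begin{itemize}
\item $\vartheta=\theta$ for $s\leq-1$;
\item $\vartheta$ is constant for $s\geq1$, and near $(0,j)$ when $L\nmid j$;
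\item $\vartheta$ is $L$ times the angular coordinate of the input end near $(0,j)$ when $L\mid j$.
\end{itemize}
Such a map exists because the winding numbers match. The connection $A^1=\vartheta^*(H_\theta\,d\theta)$ is flat, being pulled back from a circle.

Choose a function $\varrho(\theta)$ supported in $(-L,L)$ and equal to $1$ near $0$, whose translates by $L\Z$ sum to $1$. Let $B_j$ be the translate of $\varrho\cdot(A^1-A^0)$ by $j$. For $\xi\in[0,1]^{\Z/p}$ put
\[
A(\xi)=A^0+\sum_{j\in\Z}\xi_jB_j .
\]
This descends to $\Sigma$ and depends equivariantly on $\xi$. Its output Hamiltonian is $H$ on $\R/p\Z$, and its $j$th input Hamiltonian is $\xi_jK$. On each strip $|\theta-j|\leq\frac12$, the curvature integral in \eqref{eq:energy} is $O(1)$. If $j$ is good, then $A(\xi)$ is a translate of $A^1$ on this strip, and the integral is zero.

\emph{Step 2: the inputs.} Choose a smooth path of Hamiltonians $K^\tau$, $\tau\in[0,1]$, with $\|K^\tau-\tau K\|_{C^2}\leq1/p$ and $\partial_\tau K^\tau=O(1)$. We require it to be constant in $\tau$ and nondegenerate near each of $0,\frac12,1$. Choose a generic accompanying path of almost complex structures. Also fix a vector field on $[0,1]$ whose zeros are a nondegenerate source at $\frac12$ and nondegenerate sinks at $0$ and $1$.

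The two nonconstant trajectories of this field give continuation maps $f_0,f_1$ from $\CF(K^0),\CF(K^1)$ to $\CF(K^{1/2})$. The family Floer complex over the interval is
\begin{gather*}
Y=\CF(K^0)\oplus\CF(K^1)\oplus\CF(K^{1/2})[-1],\\
d(y_0,y_1,y_{1/2})=(dy_0,\ dy_1,\ f_1y_1-f_0y_0-dy_{1/2}).
\end{gather*}
Let $y_0$ and $y_1$ be representatives of the unit of least action. Continuation preserves the unit, so they extend to a cocycle $\mathbf y=(y_0,y_1,y_{1/2})$ of degree zero. We have
\begin{equation}\label{eq:inputs}
\cA(y_0)\leq1/p,\qquad\cA(y_1)\leq c_+(\phi^L)+1/p,\qquad\cA(y_{1/2})\leq O(1).
\end{equation}
The last bound holds for every cochain in $\CF(K^{1/2})$. Its generators are contractible loops of bounded length, and such loops bound discs of bounded area.

Now modify $A(\xi)$ far out on the $j$th input end. First interpolate from $\xi_jK$ to $K^{\xi_j}$, which adds at most $1/p$ to the curvature integral. Then use $K^\tau$, where $\tau$ follows the trajectory of the vector field starting at $\xi_j$. This adds $O(1)$ in general, and adds nothing if $\xi_j\in\{0,1\}$. The end is now asymptotic to $K^0$, $K^{1/2}$ or $K^1$, according as $\xi_j$ is less than, equal to, or greater than $\frac12$.

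\emph{Step 3: the cochain.} Let $\xi(z)$ be as in Lemma \ref{lem:tiling}. Consider pairs $(z,u)$, where $z$ lies in the unstable manifold of a critical point of $S^m$, and $u\colon\Sigma\to M$ solves Floer's equation for the modified connection $A(\xi(z))$. On the output end we use $J_{\theta,w(s)}$, where $w$ is the gradient trajectory with $w(0)=z$. On a compact part of $\Sigma$ we add a generic inhomogeneous perturbation depending equivariantly on $z$, so small that it adds at most $1$ to the curvature integral. Because $\Z/p$ acts freely on $S^m$, and because of the regularity in Lemma \ref{lem:tiling}, this achieves transversality. There is no bubbling, since $M$ is aspherical.

The ends of the one-dimensional moduli spaces are the usual ones of family Floer theory, and are of three kinds:
\begin{itemize}
\item a cylinder breaks off at the output, possibly together with a gradient trajectory in $S^m$;
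\item an ordinary Floer cylinder breaks off at an input;
\item some $\xi_j(z)$ tends to $\frac12$, and a cylinder counted by $f_0$ or $f_1$ breaks off at the $j$th input.
\end{itemize}
The first kind gives the differential of the family complex over $S^m$. The other two give the differential of $Y^{\otimes p}$, the opposite signs of $f_0$ and $f_1$ coming from the two sides of $\{\xi_j=\frac12\}$. Counting rigid pairs therefore defines an equivariant chain map of degree zero from $Y^{\otimes p}$ to the family complex over $S^m$.

The invariant part of that complex is $F^0\cT(\phi)/F^{m+1}\cT(\phi)$. Let $y$ be the image of the invariant cocycle $\mathbf y^{\otimes p}$, written in terms of $e_0,\dots,e_m$. Then $dy\in F^{m+1}$. The $e_0$-coefficient of $y$ is an ordinary $p$-fold product of representatives of the unit, so it represents the unit.

\emph{Step 4: the action.} Let $(z,u)$ contribute to $y$. There are $O(m+1)$ bad residues for $\xi(z)$, and each contributes $O(1)$ to the right side of \eqref{eq:energy}. By \eqref{eq:inputs}, a good residue contributes at most $2/p$ if $\xi_j=0$, and at most $c_+(\phi^L)+2/p$ if $\xi_j=1$. The good residues form $O(m+1)$ arcs, on each of which the ones occur with period $L$. So the number of good residues with $\xi_j=1$ is $p/L+O(m+1)$. Since $|c_+(\phi^L)|\leq LR$, the estimate follows.
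\end{proof}

\begin{lemma}\label{lem:kappalower}
Under the hypotheses of Proposition \ref{prop:unit},
\[
\kappa_m(\phi)\geq\frac pL\,c_-(\phi^L)-C(m+1).
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:unit} to $\phi^{-1}$, with the dual data, to obtain $y\in\cT(\phi^{-1})$. Let $w\in F^{1-m}\cT(\phi)$ be a cocycle of degree $2n+1$ whose class in $T^{2n+1}_\infty$ is not in $G_{2n-1}$. Since $\HF^j(\phi^p)=0$ for $j>2n$, we can remove leading terms one at a time and write $w=w'+dw''$, with $w'\in F^1$ and $w''\in F^{1-m}$. The $e_1$-coefficient of $w'$ is nonzero in $\HF^{2n}(\phi^p)$.

The pairing of Proposition \ref{prop:duality} vanishes between $F^i$ and $F^{i'}$ when $i+i'\geq2$. Thus $\langle y,dw''\rangle=\pm\langle dy,w''\rangle=0$, while $\langle y,w'\rangle$ is the Poincar\'e pairing of the unit with a nonzero top class. So $\langle y,w\rangle\neq0$, and some generator appearing in $w$ is dual to one appearing in $y$. Hence $\cA(w)\geq-\cA(y)$. As $c_+(\phi^{-L})=-c_-(\phi^L)$, this is the claim.
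\end{proof}

We can now treat all iterates.

\begin{proof}[Proof of Theorem \ref{thm:recurrence}]
For large $k$, let $p$ be the least prime greater than $k$, and put $r=p-k$. By the prime number theorem, $r/p\to0$. We claim that for each fixed $L$, as $k\to\infty$,
\begin{equation}\label{eq:goal}
4n\,\gamma(\phi^k;\F_p)\geq\gamma(\phi;\F_p)-\frac{\gamma(\phi^L;\F_p)}{L}-o(1).
\end{equation}
In the first two cases below, the constants depend on $H$ only through a $C^2$ bound. By continuity of $c_\pm$, we may therefore assume for each $k$ that the iterates involved are nondegenerate.

Suppose first that $c_1$ is $\tilde d$-bounded. Then the pullback of the canonical bundle to the universal cover has a unitary trivialization in which the pulled-back connection has bounded connection form. The Conley--Zehnder index of a contractible orbit can be computed by lifting the orbit and using this trivialization. Up to a bounded error, it is a fixed multiple of the winding of the determinant of the unitary part of the linearized flow (see \cite{SaZ}). That winding is a quasimorphism on the universal cover of $Sp(2n)$, and each unit of time contributes a bounded amount. So there is an integer $C_1$ such that $\CF(\phi^r)$ lies in degrees at most $C_1r$.

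Put $m=C_1r$. Lemma \ref{lem:KS}, with $\psi=\phi^k$ and $\chi=\phi^r$, gives $\beta_j(\phi^p)\leq\gamma(\phi^k)$ for $j>m$. By Lemma \ref{lem:kappalower} and \eqref{eq:kappa},
\[
\frac pL\,c_-(\phi^L)-C(m+1)\leq\kappa_m(\phi)\leq p\,c_-(\phi)+\nu\gamma(\phi^k).
\]
Add the same inequality for $\phi^{-1}$, use \eqref{eq:sum}, and divide by $p$. Since $m=o(p)$ and $2\nu\leq4np$, we obtain \eqref{eq:goal}.

Suppose next that $[\omega]$ is $\tilde d$-bounded. By Stokes' theorem on the universal cover, the action spectrum of $\phi^r$ lies in $[-C_2r,C_2r]$ for some constant $C_2$. Fix $\eta>0$. By Lemma \ref{lem:KS}, the map $\HF_t(\phi^p)\to\HF_{t+\gamma(\phi^k)+2\eta}(\phi^p)$ vanishes whenever $t\leq c_-(\phi^k)-C_2r-\eta$. Apply \eqref{eq:persistent} in case (ii) with $a=b=2n$, so that $N=\nu+1$. Take $t_0>c_-(\phi)$ and $pt_i=pt_0+i(\gamma(\phi^k)+2\eta)$. The left side is $1$, so some term on the right is nonzero. Letting $\eta\to0$ and $t_0\to c_-(\phi)$, we find
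\[
c_-(\phi^k)-C_2r\leq p\,c_-(\phi)+\nu\gamma(\phi^k).
\]
Adding the inequality for $\phi^{-1}$ gives $p\gamma(\phi)\leq(2\nu+1)\gamma(\phi^k)+2C_2r$, which implies \eqref{eq:goal}.

Finally, suppose that $\phi$ is the time-one map of an autonomous flow $\phi^t$. Corollary \ref{cor:prime} gives $4n\gamma(\phi^k)\geq\gamma(\phi^{k/p})$, and $\phi^{k/p}\to\phi$ in the Hofer metric. So \eqref{eq:goal} holds here as well.

By \eqref{eq:goal} and \eqref{eq:largep}, for every $L$,
\[
4n\liminf_{k\to\infty}\gamma^*(\phi^k)\geq\gamma(\phi;\Q)-\frac{\gamma^*(\phi^L)}{L}.
\]
If the left side is infinite there is nothing to prove. Otherwise $\gamma^*(\phi^L)$ is bounded along a sequence $L\to\infty$, and the stated inequality follows.

If $\phi\neq\id$, then $\gamma(\phi;\Q)>0$, so the lower limit is positive. In particular no positive iterate of $\phi$ is the identity, and hence $\inf_{k\geq1}\gamma^*(\phi^k)>0$. The Hofer norm is at least $\gamma^*$, and the $C^0$ statement follows from Lemma \ref{lem:C0}.
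\end{proof}

\begin{remark}
Corollary \ref{cor:prime} and \eqref{eq:largep} rule out recurrence along prime iterates on every closed aspherical manifold. The boundedness hypotheses of Theorem \ref{thm:recurrence} enter only to control the degrees or actions of $\phi^r$ across a gap between primes. We have not been able to remove them, so the question for all iterates of a non-autonomous map of a general aspherical manifold is not settled here. Since the prime varies with $k$, the argument also does not bound $\gamma(\phi^k)$ from below over one fixed field. We do not know whether the factors $2n+1$ and $4n$ in Corollary \ref{cor:prime} can be replaced by constants independent of the dimension.
\end{remark}

\end{document}
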